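\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal delocalization for sparse random graphs]{Sparse Random Graphs:\\ Optimal Delocalization in the Infinity Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
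The eigenvectors of a random graph are expected to resemble random unit vectors, whose largest coordinate has order $\sqrt{\log n/n}$. This bound is known for dense random matrices. For the graph $G(n,p)$ with $np$ of order $\log n$, the best estimate so far has been $n^{-1/2+o(1)}$.

We prove the bound $O(\sqrt{\log n/n})$ throughout the delocalized phase of $G(n,p)$ whenever $np=\Omega(\log n)$. It follows from a stronger statement: the empirical distribution of the coordinates of every such eigenvector is subgaussian at scale $n^{-1/2}$. The proof builds on the iterative leave-one-out method of Bhardwaj and Vu, in which a weak estimate for a minor yields a strong estimate for the whole matrix. We run it with an Orlicz norm in place of the infinity norm, and with a random block of rows in place of a single row.

As an application, we show that for $p\ge C\log n/n$ every non-trivial eigenvector has exactly two nodal domains. This settles the nodal domain problem of Dekel, Lee, and Linial down to a constant multiple of the connectivity threshold.
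\end{abstract}

\maketitle

\section{Introduction}

\subsection{Delocalization for Wigner matrices}
A unit vector in $\mathbb R^n$ is called delocalized if its mass is spread over many coordinates, and the usual way to measure this is the infinity norm. The benchmark is a uniform point on the sphere, for which $\|u\|_\infty=(1+o(1))\sqrt{2\log n/n}$. By rotational invariance, each eigenvector of a matrix from the Gaussian orthogonal ensemble has this distribution.

For other Wigner matrices, Erd\H os, Schlein, and Yau \cite{ESY} obtained bounds of the form $(\log n)^{O(1)}n^{-1/2}$. Vu and Wang \cite{VW} reached the order $\sqrt{\log n/n}$ in the bulk of the spectrum when the entries are bounded. Benigni and Lopatto \cite{BL} reached it for all eigenvectors when the entries are subexponential. See \cite{OVW} for a survey.

\subsection{Sparse graphs and the delocalized phase}
Let $A$ be the adjacency matrix of $G(n,p)$. We assume $p\le1/2$ throughout, and set
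\[
d:=np(1-p),\qquad H:=A/\sqrt d .
\]
We call the largest eigenvalue of $H$ \emph{trivial}. The other eigenvalues, and their eigenvectors, are \emph{non-trivial}. All eigenvectors have unit length.

After standardization, an entry of $A$ can be as large as $p^{-1/2}$, so the optimal bounds above do not extend to $p\to0$. Dekel, Lee, and Linial \cite{DLL} asked how large the coordinates of the eigenvectors of $G(n,p)$ can be. Table~\ref{table} lists the progress for sparse graphs.

When $np$ has order $\log n$, the degrees no longer concentrate. Vertices of very small degree can create localized eigenvectors near $0$, and vertices of degree above $2np$ create them outside $[-2,2]$. Alt, Ducatez, and Knowles \cite{ADK1,ADK2,ADK3} determined where this happens. Fix $\eps>0$ and put $b_*:=1/(2\log2-1)\approx2.59$. The delocalized phase consists of the following cases, where $\lambda$ is an eigenvalue of $H$.
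\begin{itemize}
\item[(I)] $np\ge(b_*+\eps)\log n$, and $\lambda$ is non-trivial.
\item[(II)] $np\ge(1+\eps)\log n$, and $|\lambda|\le2-\eps$.
\item[(III)] $np\ge\eps\log n$, and $\eps\le|\lambda|\le2-\eps$.
\end{itemize}

\begin{theorem}[\cite{EKYY,HKM,ADK1,ADK2}]\label{old}
With probability $1-o(1)$, every eigenvector $u$ covered by (I), (II), or (III) satisfies $\|u\|_\infty\le n^{-1/2+o(1)}$.
\end{theorem}

The thresholds $b_*$ and $1$ are sharp. Recent papers carry this theory over to directed and bipartite graphs \cite{AT,AW}.

\begin{table}[h]
\begin{tabular}{||l|c|c||}
\hline
Result & Range & Bound on $\|u\|_\infty$\\
\hline
Tran, Vu, Wang '13 \cite{TVW} & $np/\log n\to\infty$ & $o(1)$\\
\hline
Erd\H os, Knowles, Yau, Yin '13 \cite{EKYY} & $np\ge(\log n)^{C}$ & $(\log n)^{C}n^{-1/2}$\\
\hline
He, Knowles, Marcozzi '19 \cite{HKM} & $np\ge C\log n$ & $n^{-1/2+o(1)}$\\
\hline
Alt, Ducatez, Knowles '21, '22 \cite{ADK1,ADK2} & (I), (II), (III) & $n^{-1/2+o(1)}$\\
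\hline
This paper & (I), (II), (III) & $C\sqrt{\log n/n}$\\
\hline
\end{tabular}
\vskip2mm
\caption{Infinity norm bounds for eigenvectors of sparse random graphs.}\label{table}
\end{table}

{\it Notation.} We take $n$ sufficiently large whenever needed. Constants never depend on $n$ or $p$, and $c,C$ may change from line to line. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\one$ for the all-one vector, and $J=\one\one^\top$. Restrictions to an index set $S$ are written $w_S$, $M_{SS}$, $M_{S\cdot}$, and $M_{\cdot S}$. For $w\in\C^n$, let
\[
\|w\|_{(s)}:=\Big(\frac1n\sum_j|w_j|^s\Big)^{1/s},\qquad
\|w\|_\psi:=\inf\Big\{t>0:\frac1n\sum_je^{|w_j|^2/t^2}\le2\Big\}.
\]
Thus $\|w\|_\psi$ is the subgaussian norm of a uniformly chosen coordinate, and
\begin{equation}\label{norms}
\|w\|_{(2)}\le\|w\|_\psi\le2\|w\|_\infty,\qquad \|w\|_\infty\le\sqrt{\log 2n}\,\|w\|_\psi .
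\end{equation}

\section{New results}

\subsection{The optimal bound}
The comparison with the sphere suggests the following question.

\begin{question}
Can $n^{-1/2+o(1)}$ in Theorem \ref{old} be replaced by $O(\sqrt{\log n/n})$?
\end{question}

To our knowledge, even a polylogarithmic factor was not available for $np=\Theta(\log n)$. We answer the question in all three cases.

\begin{theorem}[Optimal delocalization]\label{main}
For every $\eps>0$ there is a constant $C$ such that, with probability $1-o(1)$, every eigenvector $u$ covered by (I), (II), or (III) satisfies
\[
\|u\|_\psi\le\frac C{\sqrt n}\qquad\text{and}\qquad\|u\|_\infty\le C\sqrt{\frac{\log n}n}.
\]
\end{theorem}

Case (I) includes the eigenvectors at the edges $\pm2$. The first inequality also gives $\sum_xu_x^4=O(1/n)$ and, by Jensen's inequality,
\[
\sum_{x\in U}u_x^2\le C^2\,\frac{|U|}n\log\frac{2n}{|U|}\qquad\text{for every non-empty }U\subset[n].
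\]
Up to constants, these are the bounds that hold for a uniform point on the sphere.

\subsection{Main theorems: Stable energies}
The three cases are instances of one condition on the degrees. Let $W:=(A-pJ)/\sqrt d$ and
\begin{equation}\label{alpha}
\alpha_x:=\sum_yW_{xy}^2=1+\frac{1-2p}{\sqrt d}(W\one)_x=1+\frac{1-2p}{1-p}\Big(\frac{\deg x}{np}-1\Big).
\end{equation}
For $z=E+i\eta$ with $\eta>0$, let $m=m(z)$ be the Stieltjes transform of the semicircle law. It satisfies $m+1/m=-z$, $\im m>0$, and $|m|\le1$.

\begin{definition}
An energy $E\in[-1/\kappa,1/\kappa]$ is \emph{$\kappa$-stable} if $|z+\alpha_xm(z)|\ge\kappa$ for every vertex $x$ and every $z=E+i\eta$ with $\eta>0$.
\end{definition}

\begin{theorem}\label{stable}
For all constants $b,\kappa,K>0$ there is a constant $C$ such that the following holds for $np\ge b\log n$. With probability at least $1-n^{-K}$, every eigenvector $u$ of $H$ with a $\kappa$-stable eigenvalue satisfies $\|u\|_\psi\le C/\sqrt n$.
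\end{theorem}

The next statement shows that no bound of order $o(\sqrt{\log n/n})$ can hold with a polynomially small failure probability.

\begin{proposition}[Optimality]\label{lower}
For every $\nu>0$ there is $c>0$ such that, for $np\ge3\log n$, an eigenvector $u$ of the smallest eigenvalue satisfies $\|u\|_\infty\ge c\sqrt{\log n/n}$ with probability at least $n^{-\nu}$.
\end{proposition}

\subsection{Main theorems: A local law for random blocks}
Let $G=G(z):=(H-z)^{-1}$. Write $g=(G_{xx})_x$ for its diagonal and $\bar m=\frac1n\sum_xG_{xx}$. Set
\[
k:=\lceil\log n\rceil .
\]
Let $T$ be the set of values taken by $k$ independent uniform samples from $[n]$. Let $T'$ be an independent copy of $T$, and call $S:=T\cup T'$ the \emph{random block}. The symbols $\P_S$ and $\P_T$ refer to these choices alone, with the graph held fixed. Define
\[
\Lambda_S(z):=\big\|G_{SS}^{-1}+\diag(z+\alpha_xm)_{x\in S}\big\|,\qquad\theta(z):=\|g-m\one\|_{(1)} ,
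\]
where $G_{SS}^{-1}$ means the inverse of $G_{SS}$.

\begin{theorem}[Local law]\label{locallaw}
For all constants $b,\kappa,\eps,K>0$ there is a constant $C$ such that the following holds for $np\ge b\log n$. With probability at least $1-n^{-K}$, for every $\kappa$-stable $E$ and every $z=E+i\eta$ with $C\log n/n\le\eta\le1$,
\[
\P_S\{\Lambda_S(z)>\eps\}\le n^{-3}\qquad\text{and}\qquad\theta(z)\le\eps .
\]
\end{theorem}

Any two vertices lie in $S$ with probability at least $n^{-2}$. For $\eps\le\kappa/2$, the theorem therefore gives
\[
\max_{x,y}\Big|G_{xy}+\frac{\delta_{xy}}{z+\alpha_xm}\Big|\le\frac{2\eps}{\kappa^2}.
\]
The approximation $G_{xx}\approx-1/(z+\alpha_xm)$ is due to \cite{ADK1}, where it is proved for $\eta\ge n^{-1+c}$. Theorem \ref{locallaw} extends it to $\eta$ of order $\log n/n$.

\begin{remark}[What is not covered]
We determine the order of the bound and do not identify the best constant. Also, \cite{ADK1} proves Theorem \ref{old} in case (III) for $\sqrt{\log n}\ll np\ll\log n$, a range that we do not treat.
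\end{remark}

\subsection{Sketch of the proofs and main new ideas}
Our starting point is the iterative leave-one-out method of Bhardwaj and Vu \cite{BV}, which they developed for the leading singular vectors of a low rank matrix with noise. A coordinate is controlled by the inner product of a random row $\zeta$ with a vector $w$ computed from the matrix without that row. Bernstein's inequality bounds this product in terms of $\|w\|_\infty$. Their key observation is that the estimate needed for the minor is weaker than the estimate obtained for the matrix. The argument can then be iterated, starting from a trivial bound.

In \cite{BV} the gain comes from the strength of the signal, and our problem has no signal. Bernstein's inequality gives
\[
|\langle\zeta,w\rangle|\le C\sqrt{\log n}\,\|w\|_{(2)}+C\frac{\log n}{\sqrt d}\|w\|_\infty ,
\]
and for $d=\Theta(\log n)$ the last coefficient has order $\sqrt{\log n}$. We restore the gain with two changes.

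First, we measure $w$ by $\sqrt k\|w\|_\psi$, which dominates $\|w\|_\infty$ up to a constant. This quantity enters Bernstein's inequality with a coefficient that can be made as small as we like (Lemma \ref{bernstein}). To iterate, we must then reproduce the stronger norm, which a single coordinate does not reveal. The Euclidean norm on $k$ random coordinates does reveal it (Lemma \ref{sampling}). This is why we leave out a block of rows.

Second, \cite{BV} leaves out more rows in each round and takes a union bound over all left-out sets. For us, this would cost the logarithmic factors that we want to save. We track the fraction of exceptional blocks instead, and we return to the full matrix after each round. The rounds are indexed by $\eta$, as in the usual continuity argument for local laws \cite{ESY,EKYY}. Within a round, we compare the left-out rows with a fresh copy, in the spirit of the local resampling of \cite{BKY}.

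\section{An application}

Let $u$ be an eigenvector of a graph. Its \emph{strong nodal domains} are the connected components of the subgraphs induced by $\{u>0\}$ and by $\{u<0\}$. Its \emph{weak nodal domains} are defined in the same way from $\{u\ge0\}$ and $\{u\le0\}$. They matter in spectral partitioning, where one splits a graph by the signs of an eigenvector.

For constant $p$, Dekel, Lee, and Linial \cite{DLL} proved that two nodal domains cover all but a bounded number of vertices. Their experiments suggested that no vertex is left over. Arora and Bhaskara \cite{AB} confirmed this for $p\ge n^{-1/19+\eps}$. Later work showed that the two domains have nearly equal size for $p\ge n^{-c}$ \cite{HR}, and that weak and strong domains coincide for $np\ge(\log n)^{C}$ \cite{LL}. We count the domains for all $p\ge C\log n/n$.

\begin{theorem}[Two nodal domains]\label{nodal}
There are absolute constants $c,C>0$ such that the following holds with probability $1-o(1)$ for $np\ge C\log n$. For every non-trivial eigenvector $u$, every vertex has at least $cnp$ neighbors where $u>0$ and at least $cnp$ neighbors where $u<0$. Moreover, $u$ has exactly two strong and exactly two weak nodal domains.
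\end{theorem}

The density is optimal up to the value of $C$, since the graph has isolated vertices for $np\le(1-\eps)\log n$.

\subsection*{The outline of the rest of the paper.}
Section \ref{prep} contains the tools. Section \ref{deduce} derives Theorems \ref{main} and \ref{stable} from the local law, whose proof takes up Sections \ref{iteration}, \ref{oneround}, and \ref{freshproof}. Proposition \ref{lower} and Theorem \ref{nodal} are proved in Sections \ref{lowerproof} and \ref{nodalproof}.

\section{Preparation}\label{prep}

From now on $np\ge b\log n$, so that $k/d\le3/b$.

\subsection{Linear Algebra}
Let $G^{(S)}$ be the resolvent of the minor of $H$ on $[n]\setminus S$, padded with zeros to size $n\times n$. Define $g^{(S)}$, $\bar m^{(S)}$, and $\theta^{(S)}$ from $G^{(S)}$ in the same way as before.

\begin{fact}[Resolvent identities]
For $\phi\in\C^n$ and non-empty $S\subset[n]$,
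\begin{align}
\eta\|G\phi\|^2&=\im\,\phi^*G\phi,\label{ward}\\
-G_{SS}^{-1}&=zI-H_{SS}+H_{S\cdot}G^{(S)}H_{\cdot S},\label{schur1}\\
G^{(S)}&=G-G_{\cdot S}G_{SS}^{-1}G_{S\cdot},\label{schur2}\\
\|g-g^{(S)}\|_{(1)}&\le|S|/(n\eta).\label{trace}
\end{align}
\end{fact}

The first three are the Ward identity and the Schur complement formulas. When $S=\{x\}$, they give $\sum_j|G_{jj}-G^{(S)}_{jj}|=\|Ge_x\|^2/|G_{xx}|\le1/\eta$. Removing one vertex at a time yields \eqref{trace}.

\begin{fact}[The trivial eigenvector]\label{perron}
Suppose $\|W\|\le C_0$. Put $e=\one/\sqrt n$ and $f=np/\sqrt d\ge\sqrt d$, and let $P$ be the projection onto the span of the non-trivial eigenvectors. The trivial eigenvalue is at least $f-C_0$, the others lie in $[-C_0,C_0]$, and
\[
\|Pe\|\le2C_0/f,\qquad\max_x\alpha_x\le C_0^2,\qquad\|\alpha-\one\|_{(2)}\le C_0/\sqrt d .
\]
\end{fact}

Indeed, $H=W+fee^\top$, so the claims on eigenvalues follow from Weyl's inequalities. The first bound follows from $fPe=HPe-PWe$, and the other two from \eqref{alpha}.

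\subsection{Probability}
We use three published inequalities.

\begin{theorem}[{\cite[Remark 3.13]{BvH}}]\label{bvh}
Let $X$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, centered, and bounded by $L$. If $\max_i\sum_j\E X_{ij}^2\le1$, then $\P\{\|X\|\ge4+t\}\le n\exp(-ct^2/L^2)$ for all $t\ge0$, with an absolute constant $c>0$.
\end{theorem}

Hence, for every $K$, there is $C_0=C_0(b,K)\ge1$ such that $\|W\|\le C_0$ with probability at least $1-n^{-K}$.

\begin{theorem}[Decoupling, \cite{dlPMS}]\label{decouple}
Let $(X_i)$ be finitely many independent random variables, let $(X_i')$ be an independent copy, and let the functions $F_{ij}$ take values in a Banach space. With an absolute constant $C$, for all $t>0$,
\[
\P\Big\{\Big\|\sum_{i\ne j}F_{ij}(X_i,X_j)\Big\|\ge t\Big\}\le C\,\P\Big\{C\Big\|\sum_{i\ne j}F_{ij}(X_i',X_j)\Big\|\ge t\Big\}.
\]
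\end{theorem}

\begin{theorem}[Talagrand's inequality, \cite{Massart}]\label{talagrand}
Let $a_1,\dots,a_n$ be independent Bernoulli$(p)$ variables, let $\mathcal F\subset[0,1]^n$, and put $X=\sup_{h\in\mathcal F}|\sum_y(a_y-p)h_y|$. With an absolute constant $C$, we have $\P\{X>2\E X+C(\sqrt{npt}+t)\}\le e^{-t}$ for all $t>0$.
\end{theorem}

A \emph{fresh matrix} is an $n\times2k$ matrix $B$, independent of everything else, such that the entries of $\sqrt d\,B$ are independent Bernoulli$(p)$ variables. We write $B=Z+Y$ with $Y=\E B$. An entry $\zeta$ of $Z$ has mean $0$ and variance $1/n$, and $|\zeta|\le d^{-1/2}$. By direct computation and Taylor's formula, for real $s$,
\begin{gather}
\zeta^2=\frac1n+\frac{1-2p}{\sqrt d}\,\zeta,\label{square}\\
1+\frac{s^2}{2n}e^{-|s|/\sqrt d}\le\E e^{s\zeta}\le1+\frac{s^2}{2n}e^{|s|/\sqrt d}.\label{mgf}
\end{gather}

\begin{fact}\label{block}
Fix a set $S$ with $|S|\le2k$ and a constant $K$. With probability at least $1-n^{-K}$, each of $H_{SS}$, $W_{SS}$, and $Z_{S\cdot}$ has Frobenius norm $O(k^{-1/2})$.
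\end{fact}

If $d\ge k^3$, this holds deterministically. Otherwise $p\le2k^3/n$, and the chance of $L$ successes among $4k^2$ trials is at most $(4k^2p)^L$. So each block contains $O(1)$ successes with the required probability, while the centering contributes at most $2kp/\sqrt d$.

\subsection{Two lemmas on the subgaussian norm}
The first lemma recovers $\|w\|_\psi$ from a random block.

\begin{lemma}[Sampling]\label{sampling}
If $w\in\C^n$ and $\P_T\{\|w_T\|>t\}\le1/n$, then $\sqrt k\|w\|_\psi\le Ct$ with an absolute constant $C$. In particular, $\sqrt k\|w\|_\psi\le C\|w\|$ for every $w$.
\end{lemma}

\begin{proof}
We may take $t=1$. A given index lies in $T$ with probability greater than $1/n$, so $\|w\|_\infty\le1$.

For an integer $1\le s\le k$, let $L=\{j:|w_j|^2>1/s\}$. Suppose $|L|\ge2s$. With probability at least $(|L|/2n)^s$, the first $s$ samples are distinct elements of $L$, and then $\|w_T\|>1$. Hence $|L|/n\le2n^{-1/s}$. If $|L|<2s$, then $|L|/n\le2n^{-1/2}$. In both cases $|L|/n\le2n^{-1/(2s)}$.

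For $k^{-1/2}\le r\le1$, choose $s=\lceil r^{-2}\rceil\le2r^{-2}$. The fraction of indices with $|w_j|>r$ is at most $2n^{-r^2/4}\le2e^{-kr^2/5}$. This bound is trivially true for all other $r>0$. Integrating the tail proves the lemma.
\end{proof}

The second lemma is the source of the gain.

\begin{lemma}[Bernstein's inequality with a small coefficient]\label{bernstein}
For all constants $\delta,K>0$ there is $C=C(b,\delta,K)$ with the following property. If $F$ is a deterministic complex matrix with $n$ rows and at most $2k$ columns, then with probability at least $1-n^{-K}$,
\[
\|Z^\top F\|\le\sqrt k\,\sup_{\|\phi\|=1}\big(C\|F\phi\|_{(2)}+\delta\|F\phi\|_\psi\big).
\]
\end{lemma}

\begin{proof}
By treating real and imaginary parts separately, we may assume that $F$ is real. For a real vector $w\ne0$, let $\rho=\rho(w)$ be the least number with $\frac1n\sum_je^{|w_j|/\rho}\le2$.

Choose $c=c(b)\le1/2$ with $c\sqrt k\le\sqrt d/2$, and put $t=c\sqrt k/\rho$. Let $\chi\in\mathbb R^{2k}$ be a unit vector. By \eqref{mgf} and the inequality $y^2\le8e^{y/2}$ for $y\ge0$,
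\[
\log\E\exp(t\,w^\top Z\chi)\le\frac{t^2}{2n}\sum_jw_j^2e^{|w_j|/(2\rho)}\le8t^2\rho^2\le2k .
\]
Thus $\P\{w^\top Z\chi>L\sqrt k\rho\}\le e^{(2-cL)k}$. Let $\chi$ and $\phi$ run over $1/4$-nets of their unit spheres, and take $w=F\phi$. There are at most $9^{4k}$ pairs. For a large constant $L=L(b,K)$, with probability at least $1-n^{-K}$,
\[
\|Z^\top F\|\le2L\sqrt k\,\sup_{\|\phi\|=1}\rho(F\phi).
\]

It remains to show that for every $\delta'>0$ there is $C'$ with $\rho(w)\le C'\|w\|_{(2)}+\delta'\|w\|_\psi$ for all $w$. The moment descriptions of the two Orlicz norms give
\[
\rho(w)\le C\sup_{s\ge2}\frac{\|w\|_{(s)}}s,\qquad\|w\|_{(s)}\le C\sqrt s\,\|w\|_\psi,
\]
with an absolute $C$. The range $s\ge s_0$ contributes at most $C^2s_0^{-1/2}\|w\|_\psi$, which is at most $\delta'\|w\|_\psi$ for a large $s_0$. For $s\le s_0$, H\"older's inequality gives
\[
\|w\|_{(s)}\le\|w\|_{(s_0)}\le\|w\|_{(2)}^{a}\|w\|_{(2s_0)}^{1-a}
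\]
with $a=a(s_0)\in(0,1)$. Young's inequality now gives the claim.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{stable} via Theorem \ref{locallaw}}\label{deduce}

\begin{proof}[Proof of Theorem \ref{stable}]
Apply Theorem \ref{locallaw} with $\eps=\kappa/2$, and take $\eta=C\log n/n$. Let $u$ have a $\kappa$-stable eigenvalue $\lambda$, and set $z=\lambda+i\eta$. Whenever $\Lambda_S(z)\le\kappa/2$, we have $\|G_{SS}\|\le2/\kappa$. The matrix $\im G-uu^\top/\eta$ is positive semi-definite. Therefore
\[
\|u_T\|^2\le\|u_S\|^2\le\eta\|G_{SS}\|\le2\eta/\kappa
\]
with $\P_S$-probability at least $1-n^{-3}$. Lemma \ref{sampling} gives $\|u\|_\psi=O(\sqrt{\eta/k})=O(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{stable} and \eqref{norms}, it suffices to show that, with probability $1-o(1)$, the eigenvalues in question are $\kappa$-stable for some $\kappa=\kappa(\eps)>0$. They are bounded, by Theorem \ref{bvh} and Fact \ref{perron}.

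The Chernoff exponent for the degrees is $h(a)=a\log a-a+1$, with $h(0)=1$ and $h(2)=1/b_*$. By a union bound, there is $c=c(\eps)\in(0,1)$ such that the following holds with probability $1-o(1)$. In cases (I) and (II) all degrees are at least $cnp$, and in case (I) they are also at most $(2-c)np$. By \eqref{alpha}, $\alpha_x$ lies between $1$ and $\deg x/(np)$.

In case (I), we use $z=-m-1/m$ to get
\begin{equation}\label{caseI}
|z+\alpha_xm|=\frac{|1-(\alpha_x-1)m^2|}{|m|}\ge1-|\alpha_x-1|\ge c .
\end{equation}
For $|E|\le2-\eps$ and $\eta\le1$, the quantity $\im m$ is bounded below by a positive constant. So $\im(z+\alpha_xm)$ is bounded below for all $\eta>0$ as soon as $\alpha_x$ is. This settles case (II), and case (III) for vertices with $\alpha_x\ge\eps/2$. For the remaining vertices in case (III), $|z+\alpha_xm|\ge|E|-\alpha_x\ge\eps/2$.
\end{proof}

\section{Proof of Theorem \ref{locallaw}}\label{iteration}

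Fix a constant $\Gamma\ge1$. Call a block $S$ \emph{tame} at $z$ if $\|G_{SS}\|\le\Gamma$ and $\|G_{SS}^{-1}\|\le\Gamma$, and set
\[
\gamma(z):=\P_S\{S\text{ is not tame at }z\}.
\]
Tameness is our weak estimate. The next lemma is one round of the iteration.

\begin{lemma}[Iterative Lemma]\label{iterative}
Given constants $b,C_0,R,\Gamma,\eps,K$, there is a constant $C_1$ with the following property. For every constant $\delta>0$ there is $C\ge1$ such that, for each fixed $z$ with $|z|\le R$ and $\eta\ge Ck/n$, the implication below holds with probability at least $1-n^{-K}$.

If $\|W\|\le C_0$ and $\gamma(z)\le n^{-3}$, then
\begin{gather}
\P_S\big\{\Lambda_S(z)>\eps/2+C_1\sqrt{\theta(z)}\big\}\le\gamma(z)+n^{-10},\label{outA}\\
\|\one+(z+\bar m)g\|_{(2)}\le\delta.\label{outB}
\end{gather}
\end{lemma}

It is important that $C_1$ does not depend on $\delta$.

\begin{proof}[Proof of Theorem \ref{locallaw} given Lemma \ref{iterative}]
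We may assume $\kappa\le1$ and $\eps\le\kappa/4$. Choose $C_0\ge1$ so that $\|W\|\le C_0$ with probability at least $1-n^{-K-1}$. Set
\[
R=\kappa^{-1}+2,\qquad\Gamma=4\kappa^{-1}+2(C_0+R)^2 .
\]
Take $C_1$ from the lemma, with $K+8$ in place of $K$. Choose $\delta$ so that $6\sqrt\delta\le\min\{\eps/2,(\eps/4C_1)^2\}$, and let $C$ be the resulting constant.

Consider the grid of points $z\in n^{-3}(\mathbb Z+i\mathbb Z)$ with $|z|\le R$ and $Ck/n\le\eta\le1$. It has $O(n^6)$ points. With probability at least $1-n^{-K}$, we have $\|W\|\le C_0$ and the implication of the lemma holds at all of them. The rest of the proof is deterministic.

We have $\|H_{\cdot S}\|\le C_0+2\sqrt k$. By \eqref{schur1}, the functions $m$, $\bar m$, $\theta$, and $\Lambda_S$ are $O(n^2)$-Lipschitz on $\{\eta\ge k/n\}$. Given a $\kappa$-stable energy, let $E$ be the nearest grid energy, and let $z_j=E+i(1-jn^{-3})$ be the grid points above it. Then
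\begin{equation}\label{halfstable}
|z_j+\alpha_xm(z_j)|\ge\kappa/2\qquad\text{for all }x\text{ and }j.
\end{equation}
We prove by induction on $j$ that
\begin{equation}\label{induction}
\gamma(z_j)\le jn^{-10},\qquad\theta(z_j)\le6\sqrt\delta,\qquad\P_S\{\Lambda_S(z_j)>3\eps/4\}\le(j+1)n^{-10}.
\end{equation}

\vskip2mm
{\noindent\it The first inequality.} At $z_0$ we have $\|G\|\le1$. Let $\phi$ be a unit vector supported on $S$. Then $|\langle e,\phi\rangle|\le\sqrt{2k/n}$, so $\|P\phi\|^2\ge1/2$ by Fact \ref{perron}. By \eqref{ward},
\[
\|G_{SS}\phi_S\|\ge\im\,\phi^*G\phi=\|G\phi\|^2\ge\tfrac12(C_0+R)^{-2}.
\]
Hence $\gamma(z_0)=0$. For $j\ge1$, a block with $\Lambda_S(z_{j-1})\le3\eps/4$ has $\Lambda_S(z_j)\le\kappa/4$. By \eqref{halfstable}, it satisfies $\|G_{SS}\|\le4/\kappa$ and $\|G_{SS}^{-1}\|\le R+C_0^2+1$ at $z_j$, so it is tame there. Thus $\gamma(z_j)\le jn^{-10}$.

\vskip2mm
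{\noindent\it The second inequality.} Since $j\le n^3$, the lemma applies at $z_0,\dots,z_j$. Averaging the coordinates in \eqref{outB} gives
\[
|\bar m-m|\,|\bar m-1/m|=|1+z\bar m+\bar m^2|\le\delta
\]
at these points. So $\bar m$ is within $\sqrt\delta$ of $m$ or of $1/m$. At $z_0$ it must be $m$, because $\im(1/m)<-1$ and $\im\bar m>0$.

The distance $|m-1/m|=|z^2-4|^{1/2}$ decreases along the sequence. While it exceeds $3\sqrt\delta$, the value $\bar m$ cannot switch roots, since each step moves all quantities by $O(1/n)$. After that, either root gives $|\bar m-m|\le4\sqrt\delta$. So this bound holds at $z_j$, and $|z_j+\bar m|\ge|1/m|-4\sqrt\delta\ge1/2$.

Subtracting the mean from the vector in \eqref{outB} leaves $(z+\bar m)(g-\bar m\one)$ and does not increase the norm. Hence $\|g-\bar m\one\|_{(2)}\le2\delta$ and $\theta(z_j)\le6\sqrt\delta$.

\vskip2mm
{\noindent\it Conclusion of the proof.} The third inequality in \eqref{induction} now follows from \eqref{outA} and the choice of $\delta$. Every $z$ above the given stable energy with $Ck/n\le\eta\le1$ is within $2n^{-3}$ of some $z_j$. The Lipschitz bounds complete the proof.
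\end{proof}

\section{Proof of Lemma \ref{iterative}}\label{oneround}

The main step describes how a resolvent with bounded blocks acts on a fresh matrix.

\begin{proposition}\label{fresh}
Given constants $b,C_0,R,\Gamma,\delta,K$, there is a constant $C$ with the following property. Fix a graph with $\|W\|\le C_0$ and a point $z$ with $|z|\le R$ and $\eta\ge Ck/n$. Suppose $\P_S\{\|G_{SS}\|>\Gamma\}\le n^{-3}$. Then, with probability at least $1-n^{-K}$ over $S$ and a fresh matrix $B=Z+Y$,
\begin{gather}
\|G_{S\cdot}B\|\le\delta,\label{f1}\\
\sqrt k\,\sup_{\|\chi\|=1}\|GB\chi\|_\psi\le\delta,\label{f2}\\
\Big\|B^\top GB-\diag\Big(\sum_jG_{jj}Z_{jx}^2\Big)_x\Big\|\le\delta.\label{f3}
\end{gather}
\end{proposition}

Each vertex lies in $S$ with probability at least $1/n$, so the hypothesis implies $\|g\|_\infty\le\Gamma$.

\begin{proof}[Proof of Lemma \ref{iterative} given Proposition \ref{fresh}]
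Put $K'=K+12$. If $\|w\|_\infty\le2\Gamma$, then $\|w\|_\psi\le4\Gamma$ and $\|w\|_{(2)}^2\le2\Gamma\|w\|_{(1)}$. By Lemma \ref{bernstein}, there is $C_2=C_2(b,\Gamma,\eps,K)$ such that every fixed $w$ of this kind satisfies
\begin{equation}\label{beta}
d^{-1/2}\|Z^\top w\|\le\eps/8+C_2\|w\|_{(1)}^{1/2}
\end{equation}
with probability at least $1-n^{-K'-12}$. Set
\[
C_1=C_2+\sqrt{2\Gamma},\qquad\delta_1=\min\{\eps/32,\delta/(6\Gamma)\}.
\]
We take $C$ large enough that $2k/(n\eta)\le\delta_1/4$ and $C_2\sqrt{2k/(n\eta)}\le\eps/8$, and large enough for the use of Proposition \ref{fresh} below.

For a matrix $M$ with $n$ rows and with columns indexed by $S$, define
\[
D_S(M):=M^\top G^{(S)}M-(\bar m^{(S)}-m)I-m\diag\Big(\sum_{j\notin S}\big(M_{jx}-p/\sqrt d\big)^2\Big)_{x\in S}.
\]
Call $M$ \emph{regular} for $S$ if we can write
\[
D_S(M)=D_1+D_2,\qquad\|D_1\|_F\le\eps/4+C_2\sqrt{\theta^{(S)}},\qquad\|D_2\|\le\delta_1 .
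\]
Regularity depends only on the minor and on the rows of $M$ outside $S$. We apply it to a fresh matrix by keeping the first $|S|$ columns. Call $S$ \emph{reliable} if a fresh matrix is regular for $S$ with probability at least $1-n^{-K'}$. This is a property of the minor alone.

\vskip2mm
{\noindent\bf The actual rows behave like fresh ones.} For fixed $S$, the rows of $H_{\cdot S}$ outside $S$ are independent of the minor and have the same law as those of a fresh matrix. Call $S$ \emph{unlucky} if it is reliable but $H_{\cdot S}$ is not regular, or if the conclusion of Fact \ref{block} (with exponent $K'$) fails for $H_{SS}$ or $W_{SS}$. A fixed $S$ is unlucky with probability at most $2n^{-K'}$. By Markov's inequality, with probability at least $1-n^{-K}$ the graph satisfies
\begin{equation}\label{unlucky}
\P_S\{S\text{ is unlucky}\}\le n^{-11}.
\end{equation}
Fix such a graph, and assume $\|W\|\le C_0$ and $\gamma(z)\le n^{-3}$.

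\vskip2mm
{\noindent\bf Almost all tame blocks are reliable.} If $S$ is tame, \eqref{schur2} gives
\[
\|B^\top G^{(S)}B-B^\top GB\|\le\Gamma\|G_{S\cdot}B\|^2 .
\]
Let $w=g-m\one$, so that $\|w\|_\infty\le2\Gamma$ and $\|w\|_{(1)}=\theta$. By \eqref{square},
\[
\sum_jG_{jj}Z_{jx}^2=m\sum_jZ_{jx}^2+(\bar m-m)+\frac{1-2p}{\sqrt d}(Z^\top w)_x .
\]
Take $D_1$ to be the diagonal matrix formed by the last term. When \eqref{beta} holds, $D_1$ obeys the required bound, since $|\theta-\theta^{(S)}|\le2k/(n\eta)$ by \eqref{trace}. The remainder $D_2$ has norm at most the left side of \eqref{f3} plus
\[
\Gamma\|G_{S\cdot}B\|^2+|\bar m-\bar m^{(S)}|+\|Z_{S\cdot}\|_F^2 .
\]
By Proposition \ref{fresh}, \eqref{trace}, and Fact \ref{block}, each of these four terms is at most $\delta_1/4$ outside an event of probability $2n^{-K'-12}$. So the joint probability that $S$ is tame and $B$ is not regular is at most $n^{-K'-11}$. Markov's inequality gives
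\begin{equation}\label{unreliable}
\P_S\{S\text{ is tame but not reliable}\}\le n^{-11}.
\end{equation}

\vskip2mm
{\noindent\bf Proof of \eqref{outA}.} By \eqref{unlucky} and \eqref{unreliable}, outside a set of $\P_S$-probability $\gamma(z)+n^{-10}$, the block $S$ is tame, reliable, and not unlucky. For such $S$, the matrix $H_{\cdot S}$ is regular. Substituting its decomposition into \eqref{schur1}, and using \eqref{trace} and Fact \ref{block}, we obtain
\begin{equation}\label{expansion}
-G_{SS}^{-1}=\diag(z+\alpha_xm)_{x\in S}+(\bar m-m)I+D_1+D_3,
\end{equation}
where $\|D_1\|_F\le3\eps/8+C_2\sqrt\theta$ and $\|D_3\|\le3\delta_1$. Since $|\bar m-m|\le\theta\le\sqrt{2\Gamma\theta}$, this proves \eqref{outA}.

\vskip2mm
{\noindent\bf Proof of \eqref{outB}.} Let $r=\one+(z+\bar m)g$. Multiplying \eqref{expansion} by $G_{SS}$ gives
\[
I+(z+\bar m)G_{SS}=-\big(m\diag(\alpha_x-1)_{x\in S}+D_1+D_3\big)G_{SS}.
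\]
We take Frobenius norms and use $\|D_1\|_F=O(1)$ to get
\[
\sum_{x\in S}|r_x|^2\le3\Gamma^2\Big(\sum_{x\in S}(\alpha_x-1)^2+O(1)+9\delta_1^2|S|\Big).
\]
The exceptional blocks have probability at most $2n^{-3}$, and for them the left side is $O(k)$. Now average over $S$ and divide by $\E|S|\ge k$. All vertices are equally likely to lie in $S$, so
\[
\|r\|_{(2)}^2\le3\Gamma^2\|\alpha-\one\|_{(2)}^2+O(1/k)+27\Gamma^2\delta_1^2\le\delta^2 .
\]
The last step uses Fact \ref{perron} and the choice of $\delta_1$.
\end{proof}

\section{Proof of Proposition \ref{fresh}}\label{freshproof}

The graph is fixed in this section. We call a non-negative random variable $X$ \emph{bounded} if for every $K$ there is a constant $L$ with $\P\{X>L\}\le n^{-K}$. We call it \emph{small} if for all $\delta,K>0$ we have $\P\{X>\delta\}\le n^{-K}$ once $n$ and $n\eta/k$ are large enough. All thresholds may also depend on $b,C_0,R,\Gamma$. The product of a small and a bounded variable is small. We must show that the left sides of \eqref{f1}, \eqref{f2}, and \eqref{f3} are small.

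\vskip2mm
{\noindent\bf Step 1: The columns indexed by a random block.} For $U\subset[n]$, define
\[
\cN(U):=\sup\big\{\sqrt k\|G\phi\|_\psi+\sqrt\eta\,\|G\phi\|:\ \|\phi\|\le1,\ \phi\text{ supported on }U\big\}.
\]
This set function is monotone and subadditive. We claim that $\cN(T)$ is bounded.

By Markov's inequality, with probability at least $1-n^{-2}$ the set $T$ satisfies $\P_{T'}\{\|G_{SS}\|>\Gamma\}\le1/n$. Fix such a $T$, and let $\phi$ be a unit vector supported on it. Then $\|G_{TT}\|\le\Gamma$, so $\eta\|G\phi\|^2\le\Gamma$ by \eqref{ward}. Also $\P_{T'}\{\|(G\phi)_{T'}\|>\Gamma\}\le1/n$, so $\sqrt k\|G\phi\|_\psi\le C\Gamma$ by Lemma \ref{sampling}. Hence, for a constant $\tau$ depending only on $\Gamma$,
\begin{equation}\label{Ntail}
\P_T\{\cN(T)>\tau\}\le n^{-2}.
\end{equation}
Each vertex lies in $T$ with probability greater than $n^{-2}$. By monotonicity, $\cN(\{x\})\le\tau$ for all $x$.

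We amplify \eqref{Ntail} by the stopping time argument of Hoffmann-J{\o}rgensen \cite{HJ}. Reveal the $k$ samples in order and group them into segments. Close the current segment as soon as its set of values has $\cN>\tau$, and then start a new one. By subadditivity, a closed segment has $\cN\le2\tau$. Given the past, a new segment gets closed with probability at most $n^{-2}$, by \eqref{Ntail} and monotonicity. If $\cN(T)>2l\tau$, then at least $l$ segments were closed. So $\P_T\{\cN(T)>2l\tau\}\le n^{-2l}$ for every $l$, which proves the claim.

\vskip2mm
{\noindent\bf Step 2: One fresh factor.} Condition on $T$ and apply Lemma \ref{bernstein} to $F=G_{\cdot T}$. As $G$ is symmetric, for any $\delta$ and $K$ we get
\[
\|G_{T\cdot}Z\|\le\Big(C(b,\delta,K)\sqrt{\frac k{n\eta}}+\delta\Big)\cN(T)
\]
with probability at least $1-n^{-K}$. Thus $\|G_{T\cdot}Z\|$ is small.

For the mean, write $Y=y\chi_0^\top$, where $\chi_0$ is a unit vector and $y=p\sqrt{2k/d}\,\one$. We have $\|y\|^2\le4kp$, so $\|y\|^2/d\le8k/n$. Split $y=y_1+y_2$ with $y_2=Py$. By Fact \ref{perron},
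\begin{equation}\label{mean}
\|Gy_1\|+\|y_2\|=O\big(\|y\|/\sqrt d\big)=O\big(\sqrt{k/n}\big).
\end{equation}
Since $\|G_{T\cdot}\|\le\cN(T)/\sqrt\eta$, it follows that $\|G_{T\cdot}Y\|\le\|Gy_1\|+\|G_{T\cdot}\|\,\|y_2\|$ is small. The same bounds hold for $T'$, and \eqref{f1} follows.

\vskip2mm
{\noindent\bf Step 3: Two independent fresh factors.} Fix $\delta$ and $K$. By Step 2 and Markov's inequality, with probability at least $1-n^{-K}$ the matrix $Z$ satisfies $\P_T\{\|G_{T\cdot}Z\|>\delta\}\le1/n$. For such $Z$, Lemma \ref{sampling} gives $\sqrt k\|GZ\chi\|_\psi\le C\delta$ for every unit vector $\chi$. The same argument applies to $Y$. Therefore
\[
\sqrt k\,\sup_{\|\chi\|=1}\|GZ\chi\|_\psi\qquad\text{and}\qquad\sqrt k\,\sup_{\|\chi\|=1}\|GY\chi\|_\psi
\]
are small, which proves \eqref{f2}.

Let $Z'$ be an independent copy of $Z$. Apply Lemma \ref{bernstein} to $Z'$ with $F=GZ$, and to $Z$ with $F=GY$. Since $\|\cdot\|_{(2)}\le\|\cdot\|_\psi$, both $\|Z'^\top GZ\|$ and $\|Z^\top GY\|$ are small. By \eqref{mean}, so is
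\[
\|Y^\top GY\|=|y^\top Gy|\le\|y\|\,\|Gy_1\|+\frac{\|y_2\|^2}\eta=O\Big(\frac k{\sqrt n}+\frac k{n\eta}\Big).
\]

\vskip2mm
{\noindent\bf Step 4: Decoupling.} To prove \eqref{f3}, it remains to treat
\[
Z^\top GZ-\diag\Big(\sum_jG_{jj}Z_{jx}^2\Big)_x=\sum_{(i,x)\ne(j,x')}Z_{ix}Z_{jx'}G_{ij}\,e_xe_{x'}^\top .
\]
We apply Theorem \ref{decouple} to the entries of $Z$. The decoupled sum is
\[
Z'^\top GZ-\diag\Big(\sum_jG_{jj}Z'_{jx}Z_{jx}\Big)_x,
\]
and its first term is small by Step 3.

For the second term, fix $x$ and put $w=(G_{jj}Z_{jx})_j$. By \eqref{square},
\[
\|w\|^2\le\Gamma^2\big(1+d^{-1/2}\|Z^\top\one\|\big),
\]
which is bounded by Lemma \ref{bernstein}. Hence $\sqrt k\|w\|_{(2)}$ is small, and $\sqrt k\|w\|_\psi$ is bounded by Lemma \ref{sampling}. Conditioning on $Z$ and using Lemma \ref{bernstein} once more, we see that $\|Z'^\top w\|$ is small. A union bound over the $2k$ values of $x$ completes the proof. \qed

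\section{Proof of Proposition \ref{lower}}\label{lowerproof}

In the last two sections it is convenient to give the graph $n+1$ vertices and to leave out the last one, $x=n+1$. We keep the notation $H,W,G,d$ for the graph on $[n]$. The adjacency matrix of the whole graph, divided by $\sqrt d$, is
\[
\tilde H=\begin{pmatrix}H&B\\B^\top&0\end{pmatrix},
\]
where $B=a/\sqrt d=Z+Y$ is now a single fresh column. An eigenvector $(u,u_x)$ of $\tilde H$ with eigenvalue $\lambda$ satisfies
\begin{equation}\label{eigen}
(H-\lambda)u=-u_xB,\qquad B^\top u=\lambda u_x .
\end{equation}

Let $\lambda\le0$ be the smallest eigenvalue of $\tilde H$. Let $\mu\ge\lambda$ be the smallest eigenvalue of $H$, with eigenvector $v$. Restricting the positive semi-definite matrix $\tilde H-\lambda$ to the span of $(v,0)$ and $e_x$ gives $(v^\top B)^2\le(\mu-\lambda)|\lambda|$. By \eqref{eigen}, $(\mu-\lambda)\|u\|^2\le u^\top(H-\lambda)u=|\lambda|u_x^2$. Together,
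\begin{equation}\label{variational}
(v^\top B)^2(1-u_x^2)\le\lambda^2u_x^2 .
\end{equation}

Put $w=\sqrt n\,v$. By Theorems \ref{main} and \ref{bvh}, with probability at least $1/2$ we have $\|w\|_\psi=O(1)$ and $\|W\|=O(1)$. Condition on such an $H$. Then $|w^\top Y|=f|\langle v,e\rangle|=O(1)$ by Fact \ref{perron}.

Let $X=w^\top Z$ and $1\le t\le\sqrt k$. Here $k\le d$ and $t^2w_j^2\le n$, so \eqref{mgf} gives
\[
\log\E e^{tX}\ge\frac{t^2}{4n}\sum_jw_j^2e^{-|w_j|}\ge ct^2,\qquad
\log\E e^{2tX}\le\frac{2t^2}n\sum_jw_j^2e^{2|w_j|}\le Ct^2 .
\]
The last step in each chain uses $\|w\|_{(2)}=1$ and $\|w\|_\psi=O(1)$. By the Paley--Zygmund inequality, $\P\{X\ge ct-1\}\ge\frac14e^{-Ct^2}$.

Take $t$ to be a sufficiently small multiple of $\sqrt k$, depending on $\nu$. Then $v^\top B=\Omega(\sqrt{k/n})$ with unconditional probability at least $n^{-\nu/2}$. By Theorem \ref{bvh}, $|\lambda|=O(1)$ outside an event of probability $n^{-\nu-1}$. The claim follows from \eqref{variational}. \qed

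\section{Application: Two nodal domains}\label{nodalproof}

We prove Theorem \ref{nodal} in the notation of the previous section. The plan is to show that each eigenvector has nearly the same distribution on every neighborhood as on the whole graph.

Assume $np\ge100\log n$. By Chernoff's inequality and Theorem \ref{bvh}, with probability $1-O(n^{-4})$ we have $|\alpha_y-1|\le1/2$ for all $y$ and $\|W\|\le C_0$, where $C_0\ge1$ is absolute. The same holds for the whole graph. By \eqref{caseI}, all energies in $[-3C_0,3C_0]$ are then $\kappa$-stable with $\kappa=1/(3C_0)$. The non-trivial eigenvalues of $\tilde H$ lie in $[-2C_0,2C_0]$. All implicit constants in this section are absolute.

Let $\varphi$ be either of the two $1$-Lipschitz functions $\varphi(t)=\min\{1,(\pm t)_+\}$.

\vskip2mm
{\noindent\bf The whole graph.} By Theorem \ref{main} and Fact \ref{perron}, with probability $1-o(1)$ every non-trivial eigenvector of $\tilde H$ has the following property. Its uniformly chosen coordinate, multiplied by $\sqrt{n+1}$, is a variable $\xi$ with $\E\xi^2=1$, $\E\xi^4=O(1)$, and $\E\xi=o(1)$. By H\"older's inequality $\E|\xi|=\Omega(1)$, so $\E(\pm\xi)_+=\Omega(1)$. Cauchy--Schwarz gives $(\E(\pm\xi)_+)^2\le2\E\varphi(\xi)$. Hence, whichever vertex is left out,
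\begin{equation}\label{global}
\frac1n\sum_{y\le n}\varphi(\sqrt n\,u_y)\ge c_1,\qquad\sqrt n\,|u_x|=O(\sqrt k),
\end{equation}
with an absolute constant $c_1>0$.

\vskip2mm
{\noindent\bf One neighborhood.} Let $\delta>0$ be a small absolute constant. Put $\eta=C_1k/n$, with $C_1$ large in terms of $\delta$, and assume that $np/k$ is large in terms of $\delta$ and $C_1$. Consider the points $z=E+i\eta$ with $E\in\eta\mathbb Z\cap[-3C_0,3C_0]$. There are at most $n$ of them. By Theorem \ref{locallaw}, with probability $1-O(n^{-4})$ the hypotheses of Proposition \ref{fresh} hold at all of these points with $\Gamma=2/\kappa$. Condition on such an $H$, and set
\[
\mathcal V_z:=\{\re(Gq):q\in\C^n,\ \|q\|\le2\eta\}.
\]

\begin{lemma}\label{neighborhood}
For each of these points $z$, with probability $1-O(n^{-4})$,
\begin{gather}
\frac1n\sum_y|(GB)_y|+\frac1{np}\sum_ya_y|(GB)_y|=O\Big(\frac\delta{\sqrt k}\Big),\label{far}\\
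\sup_{v\in\mathcal V_z}\frac1{np}\Big|\sum_y(a_y-p)\varphi(\sqrt n\,v_y)\Big|\le\delta.\label{near}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{nodal} given Lemma \ref{neighborhood}]
By a union bound, with probability $1-o(1)$ the conclusions of the lemma hold for all $z$, both choices of $\varphi$, and every choice of the left-out vertex $x$. Given a non-trivial eigenvector with eigenvalue $\lambda$, pick $z$ with $|\lambda-z|\le2\eta$. By \eqref{eigen}, $u=(\lambda-z)Gu-u_xGB$. Taking real parts,
\[
u=v-u_x\re(GB),\qquad v\in\mathcal V_z .
\]
We use \eqref{far} to replace $u$ by $v$, then \eqref{near}, and then \eqref{far} to go back. With \eqref{global}, this gives
\[
\frac1{np}\sum_ya_y\varphi(\sqrt n\,u_y)\ge\frac1n\sum_y\varphi(\sqrt n\,u_y)-O(\delta)\ge\frac{c_1}2
\]
for small $\delta$. So $x$ has at least $c_1np/2$ neighbors of each sign.

Let $U$ be a strong nodal domain. The subgraph on $U$ has minimum degree at least $c_1np/2$. The adjacency matrix differs from $pJ$ by $O(\sqrt d)$ in norm, so
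\[
\tfrac12c_1np|U|\le p|U|^2+O(\sqrt d)\,|U| .
\]
Thus $|U|\ge c_1n/4$. By the same norm bound, two disjoint sets $U,U'$ of at least this size are joined by at least $p|U||U'|-O(\sqrt{d|U||U'|})>0$ edges. Hence there is exactly one strong domain of each sign. A vertex where the eigenvector vanishes is adjacent to both, so there are also exactly two weak domains.
\end{proof}

\begin{proof}[Proof of Lemma \ref{neighborhood}]
Let $w=GB$. By \eqref{f2}, $\|w\|_\psi\le\delta/\sqrt k$ with probability at least $1-n^{-4}$. This bounds the first sum in \eqref{far}.

The second sum is the $\ell_1$ norm of $(np)^{-1}\sum_{y,j}a_yB_jG_{yj}e_y$. Let $a'$ be an independent copy of $a$. By Chernoff's inequality, both have at most $2np$ non-zero entries with probability $1-O(n^{-4})$. The terms with $y=j$ then contribute at most $2\Gamma/\sqrt d$. We apply Theorem \ref{decouple} in $\ell_1$ to the other terms. The decoupled sum has norm at most
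\[
\frac1{np}\sum_ya_y'|w_y|+\frac{2\Gamma}{\sqrt d}.
\]
Since $t\le t^2+1/4$, we have, conditionally on $a$,
\[
\E\exp\Big(\sum_ya_y'\frac{|w_y|}{\|w\|_\psi}\Big)\le\exp\Big(p\sum_y\big(e^{|w_y|/\|w\|_\psi}-1\big)\Big)\le e^{2np}.
\]
So $\sum_ya_y'|w_y|\le3np\|w\|_\psi$ with probability at least $1-e^{-np}$. As $d\ge k/\delta^2$, this proves \eqref{far}.

For \eqref{near}, let $s=(\sigma_ya_y)_y$, where the $\sigma_y$ are independent random signs. By \eqref{ward}, $\E\|Gs\|^2=p\|G\|_F^2\le np\Gamma/\eta$. Symmetrization and the contraction principle for $1$-Lipschitz functions vanishing at $0$ each cost a factor $2$ \cite[Lemma 6.3 and Theorem 4.12]{LT}. The expectation of the left side of \eqref{near} is therefore at most
\[
\frac{4\sqrt n}{np}\,\E\sup_{v\in\mathcal V_z}|\langle s,v\rangle|\le\frac{8\eta\sqrt n}{np}\,\E\|Gs\|\le8\sqrt{\frac{\Gamma C_1k}{np}} .
\]
Theorem \ref{talagrand} with $t=4k$ now gives \eqref{near}, because $np/k$ is large in terms of $\delta$ and $C_1$.
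\end{proof}

\end{document}
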